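\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\AAA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\SSS{\mathbb{S}}
\newcommand\TT{\mathbb{T}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cp{\mathbb{CP}}
\newcommand\bga{\boldsymbol{\gamma}}
\newcommand\bchi{\boldsymbol{\chi}}
\newcommand\bx{\mathbf{x}}
\newcommand\by{\mathbf{y}}
\newcommand\sB{\mathcal{B}}
\newcommand\sC{\mathcal{C}}
\newcommand\sF{\mathcal{F}}
\newcommand\sG{\mathcal{G}}
\newcommand\sH{\mathcal{H}}
\newcommand\sI{\mathcal{I}}
\newcommand\sK{\mathcal{K}}
\newcommand\sL{\mathcal{L}}
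\newcommand\sM{\mathcal{M}}
\newcommand\sN{\mathcal{N}}
\newcommand\sO{\mathcal{O}}
\newcommand\sP{\mathcal{P}}
\newcommand\sR{\mathcal{R}}
\newcommand\sU{\mathcal{U}}
\newcommand\sX{\mathcal{X}}
\newcommand\barM{\bar{M}}
\newcommand\eps{\varepsilon}
\newcommand\less{\setminus}
\newcommand\su{\mathfrak{su}}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Gl{Gl}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\loc{loc}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\Sym{Sym}

\begin{document}
\title[Invertibility of gluing maps]
{Invertibility of Gluing Maps and the Wall-Crossing Formula for Donaldson Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feehan and Leness proved that gluing maps for anti-self-dual connections extend continuously to the Uhlenbeck closure of the gluing data. We construct gluing maps which are homeomorphisms. Every ideal anti-self-dual connection has a neighborhood described by a single Kuranishi model, built from the Uhlenbeck spaces of $\RR^4$, with no condition on the metric, the background connection, or the multiplicities. We deduce a universal residue formula for the wall-crossing terms of the Donaldson invariants of a four-manifold with $b^+=1$ and arbitrary fundamental group. The Kotschick--Morgan conjecture follows.
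\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Kotschick and Morgan \cite{KoM} conjectured that the change in the Donaldson invariants of a four-manifold with $b^+=1$ across a wall is determined by the homotopy type. The change is an integral over the link of a family of ideal reducible connections. To compute it one must understand the Uhlenbeck compactification near points where several instantons collapse together.

As a first step, Feehan and Leness \cite[Theorem 1.1]{FL} showed that Taubes' gluing maps extend continuously to the closure of the gluing data. They listed in \cite[\S 1.3.1]{FL} the further properties that one needs: the extended maps should be embeddings, their images should be open, and finitely many images should cover. Properties of this kind are assumed as a hypothesis in their later monograph \cite{FL18}. In the present article we construct gluing maps with all three properties and use them to prove the conjecture.

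\subsection{Statement of results}
Let $G$ be a compact, connected Lie group with simple Lie algebra. We also allow rank-two Hermitian bundles $E$ with fixed determinant. In that case $G=\SU(2)$, connections are on $\su(E)$, and gauge transformations have determinant one.

Let $M_k$ be the moduli space of anti-self-dual connections of instanton number $k$ over the round sphere $S^4=\RR^4\cup\{\infty\}$, framed at $\infty$. Give
$$
\barM_k=\bigsqcup_{j=0}^k M_{k-j}\times\Sym^j(\RR^4)
$$
the Uhlenbeck topology. The group $G$ acts by changing the frame. The \emph{vertex} $o$ is the flat connection with $k$ points at the origin.

For a bundle $P$ over $X$, let $\bar\sB(P)$ be the space of pairs $([A],\by)$, where $\by\in\Sym^j(X)$ for some $j\ge0$ and $A$ is a connection on the bundle obtained from $P$ by lowering the instanton number by $j$. We call $j=|\by|$ the \emph{level}.

\begin{thm}
\label{thm:Gluing}
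Let $X$ be a closed, connected, oriented, smooth four-manifold. Let $g_\tau$ be a smooth family of metrics, parameterized by a neighborhood $C$ of the origin in a Euclidean space. Let $([A_0],\bx)\in\bar\sB(P)$, where $A_0$ is $g_0$-anti-self-dual and $\bx=\sum_{i=1}^mk_ix_i$ with distinct $x_i$. Let $\Gamma$ be the stabilizer of $A_0$, acting on $\barM_{k_i}$ by evaluation at $x_i$. Then there are a $\Gamma$-invariant open neighborhood
$$
\sO\subset C\times H^1_{A_0}\times\prod_{i=1}^m\barM_{k_i}
$$
of $(0,0,o)$, a continuous equivariant \emph{obstruction map} $\bchi:\sO\to H^2_{A_0}$, and a \emph{gluing map} $\bga:\sO/\Gamma\to C\times\bar\sB(P)$ over $C$, with the following properties.
\begin{enumerate}
\item The map $\bga$ is a topological embedding and $\bga(0,0,o)=(0,[A_0],\bx)$.
\item The map $\bga$ preserves the cycle of ideal points, read in rescaled normal coordinates at the $x_i$. On each stratum, $\bchi$ is smooth and $\bga$ is a smooth embedding.
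\item The map $\bga$ carries $\bchi^{-1}(0)/\Gamma$ homeomorphically onto an open neighborhood of $(0,[A_0],\bx)$ in the space of all $(\tau,[A],\by)$ with $F_A^{+,g_\tau}=0$.
\end{enumerate}
\end{thm}

The strata are defined by level, multiplicities, and orbit type. In contrast with \cite[Theorem 1.1]{FL}, the metric need not be generic, $A_0$ may be flat, and $G$ need not have rank one. By Uhlenbeck compactness, finitely many of these charts cover the ideal moduli space of a compact family of metrics. If $H^2_{A_0}=0$ and the metric is fixed, a neighborhood of $([A_0],\bx)$ is homeomorphic to a neighborhood of the vertex in $(H^1_{A_0}\times\prod\barM_{k_i})/\Gamma$.

Now suppose $b^+(X)=1$. Let $J=H^1(X;\RR)/H^1(X;\ZZ)$ and let $\sP\to J\times X$ be the Poincar\'e line bundle. For $\xi\in H^2(X;\ZZ)$, let $\sL_\xi\to J\times X$ have first Chern class $\xi-2c_1(\sP)$. Let $\Ind_\xi\in K(J)$ be the index of $d^*+d^+$ twisted by $\sL_\xi$. Its rank is $n=-\xi^2-2+b_1(X)$, and we put $e(\Ind_\xi)=\sum_ic_i(\Ind_\xi)t^{n-i}$.

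Define a homomorphism $\mu_\xi$ from Donaldson's algebra $\AAA(X)$ to $H^*(J\times X^\ell;\QQ)[t]$ by
\begin{equation}
\label{eq:Mu}
\mu_\xi(\alpha)=\Big(-\tfrac14\big(c_1(\sL_\xi)+t\big)^2+\sum_{i=1}^\ell[\Delta_i]\Big)\Big/\alpha,
\qquad\alpha\in H_*(X;\QQ),
\end{equation}
where $[\Delta_i]$ is dual to $\{x_i=x\}\subset X^\ell\times X$. A \emph{tautological polynomial} is a rational polynomial in the classes dual to the diagonals $\{x_i=x_j\}$ and in the pullbacks, from the $\ell$ factors, of $e(TX)$, $p_1(TX)$ and $c_1(\sL_\xi)$.

\begin{thm}
\label{thm:Wall}
For each $\ell\ge0$ there is a universal series $\sC_\ell=\sum_{j\ge0}C_{\ell,j}\,t^{-2\ell-j}$, where $C_{\ell,j}$ is a tautological polynomial of cohomological degree $2j$ and $C_{\ell,0}=2^\ell$, such that the following holds.

Let $X$ be a closed, connected, oriented, smooth four-manifold with $b^+(X)=1$. Let $w\in H^2(X;\ZZ)$ be such that no $\SO(3)$ bundle with $w_2=w\pmod2$ is flat. Let $g_\pm$ be generic metrics, with period points $\omega_\pm$ in the same component of the positive cone. Then, for $z\in\AAA(X)$ of degree $8\kappa-3(2-b_1(X))$,
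$$
D^w_{X,g_+}(z)-D^w_{X,g_-}(z)
=\sum_\lambda\frac{\epsilon\,(-1)^{\lambda^2}}{\ell!}\,
\Res_{t=0}\int_{J\times X^\ell}\frac{\sC_\ell\,\mu_\xi(z)}{e(\Ind_\xi)} .
$$
The sum is over those $\lambda\in H^2(X;\ZZ)$ for which $\xi=w-2\lambda$ satisfies $\xi\cdot\omega_-<0<\xi\cdot\omega_+$ and $\ell=\kappa+\xi^2/4$ is a non-negative integer. The sign $\epsilon$ depends only on $\ell$, $\kappa$ and $b_1(X)$.
\end{thm}

Here the homology orientation is given by an orientation of $J$ and the chosen component of the cone. The condition on $w$ is the one used in \cite{FL} to define the invariants, and it can always be arranged by a blow-up.

\begin{cor}
\label{cor:KM}
The wall-crossing terms are invariant under oriented homotopy equivalences. If $b_1(X)=0$, $h\in H_2(X)$ and $x$ is the class of a point, the term belonging to $\xi$, evaluated on $h^ax^b$, is $(-1)^{\lambda^2}$ times a polynomial in $\langle\xi,h\rangle$ and $Q_X(h)$. Its coefficients depend only on $a$, $b$, $\xi^2$, and the Euler characteristic and signature of $X$.
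\end{cor}

This contains both forms of the Kotschick--Morgan conjecture stated in \cite[\S 2.2]{FL}.

\begin{rmk}
Our map is a modification of Taubes' map, and our charts are centered at points instead of being fibered over strata of $\Sym^\ell(X)$. We therefore do not verify the hypothesis of \cite{FL18} in the form stated there, and we do not use it. We do not treat $\SO(3)$ monopoles, and we do not compute $\sC_\ell$ in closed form.
\end{rmk}

\subsection{Outline}
Taubes corrects a connection $A$ by a one-form $a=d_A^*v$. In \S\ref{sec:Reversible} we use instead the solution of $a=d^*_{A+a/2}v$. This correction is undone by changing the sign of $v$, and it still obeys estimates that do not see the concentration of curvature. Hence the inverse of the solution map is another solution map, and one continuity theorem serves for both. In \S\ref{sec:Gluing} this reduces Theorem \ref{thm:Gluing} to an implicit function theorem away from the bubbles, in which the bubbles are only a continuous parameter.

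In \S\ref{sec:Classes} we construct $\sC_\ell$. We never compare charts on their overlaps. We work with a sheaf of chains on the space of all germs of ideal connections, in which the local fundamental classes patch together because they have top degree. Theorem \ref{thm:Wall} is proved in \S\ref{sec:Wall}.

\subsection{Related articles}
Neighborhoods of cycles of distinct points were described by Donaldson \cite{D86}, \cite[\S 8.2]{DK}. Charts indexed by bubble trees are due to Taubes \cite{T88}, Feehan \cite{F95} and Chen \cite{Chen}. Feehan and Leness \cite{FL19} obtained $C^1$ charts near a single bubble, which varies in a small neighborhood of a smooth instanton. A theorem on Uhlenbeck neighborhoods is stated in \cite[\S 3.4]{FM}, but it is explained in \cite[\S 8]{FL} that the sources quoted there do not prove it. See also \cite[\S 3]{D22}.

G\"ottsche \cite{G} derived a closed wall-crossing formula from the conjecture and reported that Morgan and Ozsv\'ath had announced a proof. Chen's preprint \cite{Chen} presents a proof for simply connected manifolds, by localization on a resolution of the bubble-tree compactification. The proof in \cite{FL18} is conditional on the gluing hypothesis. For projective surfaces, residue formulas of the above shape are in \cite{GNY} and \cite{Mo}, and Mu\~noz \cite{Mu} treated certain surfaces with $b_1>0$.

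We borrow several ideas. The norm $\|\cdot\|_\sharp$ and its use are due to Taubes \cite{T89}. Applying the refined Kato inequality to $|F_A|^{1/2}$ follows \cite{Ra} and \cite{GKS}. Proposition \ref{prop:Continuity} is the analogue for our map of the continuity theorem of \cite{FL}. Proposition \ref{prop:Universal} is modeled on the universality theorem of \cite{EGL}, and the framing in \S\ref{subsec:Thick} is in the spirit of \cite{Te}.

\section{Reversible solutions to the anti-self-dual equation}
\label{sec:Reversible}

\subsection{Preliminaries}
Fix $p>4$. Connections are of class $L^p_1$ and bundle maps are of class $L^p_2$. The \emph{charge measure} of an ideal connection $(A,\by)$ is the Chern--Weil form of $A$, normalized so that its integral is the instanton number, plus the Dirac masses of $\by$. It is non-negative wherever $A$ is anti-self-dual.

\begin{defn}
We write $(A_n,\by_n)\to(A,\by)$ if the charge measures converge weakly and $A_n\to A$ in $L^p_{1,\loc}$ off $\by$, after identifying the bundles over an exhaustion. Given smoothly convergent metrics $g_n$, the convergence is \emph{tame} if, for large $n$, $A_n$ is $g_n$-anti-self-dual on a fixed neighborhood of $\by$.
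\end{defn}

For anti-self-dual connections this is Uhlenbeck convergence, by elliptic regularity.

The rest of this section takes place on $S^4$. Write $\sR^\pm=\frac13\mathrm{scal}-2W^\pm$; both operators equal $4$ for the round metric $g_\circ$. Fix a small convex $C^3$ neighborhood $\sG$ of $g_\circ$ on which $\sR^\pm\ge1$ and the Green's function of $d^*d+1$ is uniformly comparable with $\dist^{-2}$. We identify the bundles $\Lambda^{+,g}$ by orthogonal projection. The letter $c$ denotes constants that depend only on $G$ and $p$. Put $\Box_A=\nabla_A^*\nabla_A+\sR^+$ and
$$
\|f\|_\sharp=\sup_x\int\frac{|f(y)|\,dy}{\dist(x,y)^2},
\qquad
\|v\|_A=\|v\|_{L^\infty}+\big\||\nabla_Av|^2\big\|_\sharp^{1/2}.
$$

\subsection{Global estimates}
\begin{lem}
\label{lem:Estimates}
Let $g\in\sG$ and let $A$ be a connection on any $G$ bundle over $S^4$.
\begin{enumerate}
\item $\|v\|_A\le c\|\Box_Av\|_\sharp$ for every $L^p_2$ self-dual form $v$ with values in the adjoint bundle.
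\item $\int|f||\psi|^2\le c\|f\|_\sharp\|\psi\|^2_{L^2_{1,A}}$ for every function $f$ and every $L^2_1$ section $\psi$.
\item If $A$ is anti-self-dual, then $\|F_A\|_\sharp\le c\|F_A\|_{L^2}^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Delta=d^*d$. In the weak sense we have
$$
(\Delta+1)|v|\le|\Box_Av|,\qquad
\tfrac12(\Delta+1)|v|^2+|\nabla_Av|^2\le|v||\Box_Av|.
$$
Integrating both inequalities against the Green's function gives (1).

For (2) we may assume, by truncation, that $f$ is bounded and positive. Let $h=(\Delta+1)^{-1}f$, so that $0<h\le c\|f\|_\sharp$. With $u=|\psi|$,
$$
\int\frac{fu^2}{h}=\int\Big(\frac{2u\langle du,dh\rangle}{h}-\frac{u^2|dh|^2}{h^2}+u^2\Big)\le\int(|du|^2+u^2).
$$
Kato's inequality gives (2).

For (3) we use the Bochner formula and the refined Kato inequality $|\nabla_AF_A|^2\ge\frac32|d|F_A||^2$, valid for anti-self-dual connections \cite{Ra}, \cite{CGH}. For $f=(|F_A|^2+s^2)^{1/2}$, $s>0$, they give
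$$
\Delta f+\frac{|df|^2}{2f}+\frac{|F_A|^2}{f}\le c|F_A|^2 .
$$
Integrate and let $s\to0$ to obtain $\||F_A|^{1/2}\|^2_{L^2_1}\le c\|F_A\|^2_{L^2}$. Now apply Hardy's inequality $\|u^2\|_\sharp\le c\|u\|_{L^2_1}^2$.
\end{proof}

\subsection{Existence and reversibility}
Define a pointwise operator $L_v$ by $d_{A+a}^*v=d_A^*v+L_va$. For $\|v\|_{L^\infty}$ small, set
\begin{equation}
\label{eq:T}
T_vA=A+a,\qquad a=(1-\tfrac12L_v)^{-1}d_A^*v.
\end{equation}
Thus $A'=T_vA$ if and only if $A'-A=d^*_{(A+A')/2}v$. Hence
\begin{equation}
\label{eq:Reverse}
T_{-v}T_vA=A,\qquad\|v\|_{T_vA}\le c\|v\|_A,
\end{equation}
where the inequality follows from $|a|\le c|\nabla_Av|$.

One would expect $F^+(T_vA)$ to contain terms $v\otimes\nabla_A^2v$, which Lemma \ref{lem:Estimates} does not control. The next lemma shows that the only second derivative which occurs is $\Box_Av$.

\begin{lem}
For small $\|v\|_{L^\infty}$, the equation $F^+(T_vA)=\zeta$ is equivalent to
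\begin{equation}
\label{eq:Semilinear}
\Box_Av=P_1(v)F_A^++P_2(v)\zeta+Q(v)(\nabla_Av,\nabla_Av).
\end{equation}
Here the linear maps $P_i(v)$ and the bilinear map $Q(v)$ are universal rational functions of the pointwise value of $v$, regular at $v=0$.
\end{lem}

\begin{proof}
Work at a point, with an orthogonal frame $\omega_i$ of $\Lambda^+$ which is parallel there and has $|\omega_i|^2=2$. The operators $J_ia=*(\omega_i\wedge a)$ and the identity span a quaternion algebra. We have
$$
L_va=\sum_iJ_i[v_i,a],\qquad d_A^*(J_ia)=\langle\omega_i,d_A^+a\rangle .
$$
So the components of $D_Aa=(d_A^*a,d_A^+a)$ are the $d_A^*(qa)$, for $q\in\{1,J_1,J_2,J_3\}$. Since $qJ_i$ again belongs to this set up to sign,
$$
D_A(L_va)=L'_vD_Aa+\{\nabla_Av,a\},
$$
where $L'_v$ is pointwise and linear in $v$, and braces denote universal bilinear expressions. Apply $D_A$ to $a=d_A^*v+\frac12L_va$ and use the Weitzenb\"ock formula. This gives
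$$
(1-\tfrac12L'_v)D_Aa=(0,\tfrac12\Box_Av)+\{F_A^+,v\}+\{\nabla_Av,a\}.
$$
Solve for $d_A^+a$ and substitute in $F_A^++d_A^+a+(a\wedge a)^+=\zeta$. The coefficient of $\Box_Av$ equals $\frac12$ at $v=0$, so it can be inverted.
\end{proof}

\begin{prop}
\label{prop:Solution}
There are constants $0<\eps\ll\eps_0\ll1$, depending only on $G$ and $p$, with the following property. Suppose that $g\in\sG$, $\zeta\in L^p$, $\|F_A^+\|_\sharp<\eps$ and $\|\zeta\|_\sharp<\eps$. Then there is a unique $v\in L^p_2$ with $\|v\|_A\le\eps_0$ and $F^+(T_vA)=\zeta$, and it satisfies $\|v\|_A\le c\eps$. The connection $\Psi_g(A,\zeta)=T_vA$ depends smoothly and equivariantly on $(g,A,\zeta)$, and
\begin{equation}
\label{eq:PsiReverse}
\Psi_g(A,F_A^+)=A,\qquad\Psi_g\big(\Psi_g(A,\zeta),F_A^+\big)=A.
\end{equation}
\end{prop}

\begin{proof}
We establish three facts about solutions with $\|v\|_A\le\eps_0$.

\emph{Global bound.} By \eqref{eq:Semilinear} and Lemma \ref{lem:Estimates}(1), $\|v\|_A\le c(\eps+\|v\|_A^2)$. Hence $\|v\|_A\le c\eps<\eps_0$.

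\emph{Uniqueness.} Let $v,v'$ be two solutions. Put $\psi=v-v'$ and $\rho=|\nabla_Av|+|\nabla_Av'|$. Then
$$
|\Box_A\psi|\le c(|F_A^+|+|\zeta|+\rho^2)|\psi|+c\rho|\nabla_A\psi|.
$$
Pairing with $\psi$ and using Lemma \ref{lem:Estimates}(2) gives $\|\psi\|^2_{L^2_{1,A}}\le c(\eps+\eps_0)\|\psi\|^2_{L^2_{1,A}}$, so $\psi=0$. The same estimate shows that the linearization of \eqref{eq:Semilinear} is injective. As it is a compact perturbation of $\Box_A:L^p_2\to L^p$, it is invertible.

Uniqueness persists if $v'$ is only an $L^p_{2,\loc}$ solution off a finite set. Indeed, $\psi$ is bounded and $\nabla_A\psi\in L^2$, so we may integrate by parts using cutoff functions whose differentials tend to zero in $L^2$.

\emph{Local bound.} Trivialize the bundle over a ball and let $\beta$ be a cutoff function supported there. Integration by parts gives
$$
\|\beta\nabla v\|^2_{L^{2p}}\le c\eps_0\|\beta^2\nabla^2v\|_{L^p}+K.
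$$
The Calder\'on--Zygmund inequality and \eqref{eq:Semilinear} give
$$
\|\beta^2\nabla^2v\|_{L^p}\le c\|\beta\nabla v\|^2_{L^{2p}}+K(1+\|\beta\nabla v\|_{L^{2p}}).
$$
Here $K$ depends on $\beta$, and on $\|A\|_{L^p_1}$ and $\|\zeta\|_{L^p}$ over the ball, while $c$ does not. For small $\eps_0$ we obtain an interior $L^p_2$ bound for $v$ in terms of $K$.

Existence follows by the method of continuity along the segment from $F_A^+$ to $\zeta$, starting at $v=0$. Smoothness follows from the implicit function theorem. The identities \eqref{eq:PsiReverse} follow from \eqref{eq:Reverse} and uniqueness.
\end{proof}

\subsection{Continuity}
Fix $\eps_1>0$ such that $\|\zeta\|_{L^p}\le2\eps_1$ implies $\|\zeta\|_\sharp<\eps$.

\begin{prop}
\label{prop:Continuity}
Let $(g_n,A_n,\zeta_n)$ and $(g,A,\zeta)$ satisfy the hypotheses of Proposition \ref{prop:Solution}. Suppose that $g_n\to g$ and that, off a finite set $\by$, $A_n\to A$ in $L^p_{1,\loc}$ and $\zeta_n\to\zeta$ in $L^p_{\loc}$.
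\begin{enumerate}
\item $\Psi_{g_n}(A_n,\zeta_n)\to\Psi_g(A,\zeta)$ in $L^p_{1,\loc}$ off $\by$.
\item If $(A_n,\by_n)\to(A,\by)$ and the $\zeta_n$ vanish on a fixed neighborhood of $\by$, then $(\Psi_{g_n}(A_n,\zeta_n),\by_n)\to(\Psi_g(A,\zeta),\by)$ tamely.
\item Let $Y'$ be a compact domain disjoint from $\by$. The maps $\Psi_{g_n}(A_n,\cdot)|_{Y'}$, from the $\eps_1$-ball of $L^p(Y')$ to $L^p_1(Y')$, converge uniformly together with their first derivatives.
\end{enumerate}
\end{prop}

\begin{proof}
By the local bound, every subsequence of the solutions $v_n$ has a subsequence which converges off $\by$, weakly in $L^p_{2,\loc}$ and strongly in $C^1_{\loc}$. The limit solves \eqref{eq:Semilinear} off $\by$, and its norm is at most $\eps_0$ by Fatou's lemma. It equals $v$, by the extended form of uniqueness. The equation and interior estimates then give strong $L^p_{2,\loc}$ convergence. This proves (1).

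The Chern--Weil forms of $A_n$ and $\Psi_{g_n}(A_n,\zeta_n)$ differ by the differential of a transgression form. By (1), these forms converge off $\by$ to the transgression form of the limits. So the new charge measures converge correctly on test functions which are locally constant near $\by$. They are non-negative near $\by$, and (2) follows.

For (3), complexify the adjoint bundle and allow complex $\zeta$ and $v$ in \eqref{eq:T} and \eqref{eq:Semilinear}. The proof of Proposition \ref{prop:Solution} is unchanged, and our maps become holomorphic on the ball of radius $2\eps_1$. By Cauchy's estimate it suffices to prove uniform convergence on that ball.

Take any sequence $\zeta'_n$ in the ball. We may assume that it converges weakly. Since \eqref{eq:Semilinear} is linear in $\zeta$, the argument for (1) shows that the solutions for $(g_n,A_n,\zeta'_n)$ and for $(g,A,\zeta'_n)$ have the same limit in $C^1$ near $Y'$. Subtracting their equations shows that their difference tends to zero in $L^p_2(Y')$, as required.
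\end{proof}

\subsection{Variation of the metric}
\begin{prop}
\label{prop:Metric}
For each $k$ there is a convex neighborhood $\sG_k\subset\sG$ of $g_\circ$ such that, for $g\in\sG_k$, the map $R(A)=\Psi_{g_\circ}(A,0)$ is a bijection from $g$-anti-self-dual to $g_\circ$-anti-self-dual connections on any bundle of instanton number at most $k$. On framed ideal connections of total charge $k$, the map $(g,A,\by)\mapsto(g,R(A),\by)$ is a homeomorphism, and a diffeomorphism on each stratum.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Estimates}(3), we can choose $\sG_k$ so that
\begin{equation}
\label{eq:MetricSmall}
\|F_A^{+,g'}\|_\sharp<\eps\quad\text{whenever $g,g'\in\sG_k$ and $F_A^{+,g}=0$.}
\end{equation}
So $R$ is defined. By \eqref{eq:Reverse}, the solutions of $R(A)=I$ are the $g$-anti-self-dual connections $T_vI$ with $\|v\|_I\le c\eps$, where $T_v$ is formed with $g_\circ$. Write the $g$-anti-self-dual equation as $F^+=\mu F^-$ with respect to $g_\circ$. We may assume $\|\mu\|_{C^1}<\eps$.

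Let $I+a=T_vI$ and $I+a'=T_{v'}I$ be two solutions. Let $\bar A$ be their average and put $\psi=v-v'$. Their curvatures differ by $d_{\bar A}(a-a')$, so
$$
\big(a-a',\,d_{\bar A}^*(\psi-\mu^*\psi)\big)_{L^2}=0 .
$$
Each entry differs from $d_I^*\psi$ by a term bounded pointwise by
$$
c\eps(|\nabla_I\psi|+|\psi|)+c(|\nabla_Iv|+|\nabla_Iv'|)|\psi| .
$$
By Lemma \ref{lem:Estimates}(2), $\|d_I^*\psi\|^2_{L^2}\le c\eps\|\psi\|_{L^2_{1,I}}^2$. But $2\|d_I^*\psi\|_{L^2}^2=(\Box_I\psi,\psi)\ge\|\psi\|^2_{L^2_{1,I}}$. Hence $\psi=0$ and $R$ is injective.

The same estimate shows that the linearization of $v\mapsto(F^+-\mu F^-)(T_vI)$ at a solution is injective. Its symbol is uniformly close to that of $\frac12\Box_I$. So it has index zero and is invertible from $L^p_2$ to $L^p$.

Fix $I$, and consider the set of metrics in the segment from $g_\circ$ to $g$ for which $R(A)=I$ has a solution. It contains $g_\circ$, and it is open by the implicit function theorem. To see that it is closed, let $(A,\by)$ be an Uhlenbeck limit of solutions. Proposition \ref{prop:Continuity}(2) gives $([R(A)],\by)=([I],\emptyset)$, so a gauge transform of $A$ is a solution. Thus $R$ is bijective, with smooth inverse.

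The map on ideal connections is continuous by Proposition \ref{prop:Continuity}. Its inverse is continuous by Uhlenbeck compactness and injectivity. The cycle of ideal points is preserved, so no bubble appears at $\infty$ and the frames can be carried along.
\end{proof}

\section{Existence and invertibility of gluing maps}
\label{sec:Gluing}

\subsection{The thickened moduli space}
We keep the notation of Theorem \ref{thm:Gluing}. Choose normal coordinates at each $x_i$ and rescale them so that the ball of radius $\delta$ becomes the unit ball. Let $\Omega$ be the union of these open unit balls. We regard it as a subset both of $X$ and of a disjoint union $\SSS$ of $m$ spheres, and we put
$$
Y=X\less\Omega,\qquad Y'=\SSS\less\Omega .
$$
Let $\beta$ be a cutoff function equal to $1$ near $\bar\Omega$ and supported in the balls of radius $2$. Trivialize the bundle $P_0$ of $A_0$ by radial gauge around each $x_i$. Then $\beta A_0$ is a connection on the product bundle over $\SSS$. Cutting off the rescaled metrics gives metrics $\hat g_\tau$ on $\SSS$ which are conformal to $g_\tau$ near $\bar\Omega$.

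We take $\delta$ small and then shrink $C$, so that $\hat g_\tau\in\sG_{k_i}$ on the $i$-th sphere and $\|F^+(\beta A_0)\|_{L^p}<\eps_1$. We may also assume that
\begin{equation}
\label{eq:Restrict}
\text{$A_0|_Y$ has stabilizer $\Gamma$, and $H^1_{A_0}\to L^p_1(Y)/d_{A_0}L^p_2(Y)$ is injective.}
\end{equation}
Indeed, the stabilizers and the kernels decrease as $\delta\to0$, so they are eventually constant. A section over $X\less\bx$ with bounded covariant derivative extends over $X$, and this identifies the eventual values. By \eqref{eq:Restrict} there is a bounded $\Gamma$-equivariant linear map $\eta:L^p_1(Y)\to H^1_{A_0}$ which vanishes on exact forms and is the identity on $H^1_{A_0}$.

Let $\sX$ be the space of $L^p_1$ one-forms $a$ on $Y$ with $d_{A_0}^*a=0$ and $*a|_{\partial Y}=0$. We use the slice theorem for this boundary condition \cite[\S 4.2]{DK}, \cite[Chapter 8]{We}. It says that $(u,a)\mapsto u(A_0+a)$, for gauge transformations $u$ and small $a\in\sX$, identifies the quotient by $\Gamma$ with an open set of connections over $Y$.

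For use in \S\ref{sec:Wall} we allow a general perturbation. Let $W$ be a finite-dimensional vector space. Let $\sigma(\tau,a,\nu)$ be a smooth map from a neighborhood of the origin in $C\times\sX\times W$ to $L^p$ two-forms supported in $Y$. Assume that $\sigma(0,a,0)=0$, and that $\sigma'=\partial_\nu\sigma^+(0,0,0)$ maps $W$ isomorphically onto a complement of the range of $d_{A_0}^+$ over $X$.

Let $\sN$ be the space of isomorphism classes of tuples $(\tau,\nu,A,\by,\iota)$. Here $([A],\by)\in\bar\sB(P)$ with $\by\subset\Omega$, and $\iota$ identifies the bundle of $A$ with $P_0$ over $Y$. We require that
\begin{equation}
\label{eq:Thick}
a:=\iota(A)-A_0\in\sX,\qquad\big(F_A-\sigma(\tau,a,\nu)\big)^{+,g_\tau}=0 .
\end{equation}
Convergence in $\sN$ includes convergence of $\iota$. We work near the base point $(0,0,A_0,\bx,\mathrm{id})$.

\subsection{Ungluing}
Given a point of $\sN$, let $\hat A$ be the connection over $\SSS$ equal to $A$ on $\Omega$ and to $\beta(A_0+a)$ on $Y'$. The product structure over $Y'$ frames it at the points $\infty$. Its self-dual curvature is supported in $Y'$ and has $L^p$ norm less than $\eps_1$. Let $\Gl$ be the space of tuples $(\tau,h,I,\by)$, where $h\in H^1_{A_0}$ and $(I,\by)$ is a framed ideal $\hat g_\tau$-anti-self-dual connection over $\SSS$ with total charges $k_i$. Define
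$$
\Upsilon:\sN\to\Gl,\qquad\Upsilon(\tau,\nu,A,\by,\iota)=\big(\tau,\eta(a),\Psi_{\hat g_\tau}(\hat A,0),\by\big).
$$
The base point goes to $(0,0,\Theta,\bx)$, where $\Theta$ is flat, because an anti-self-dual connection on the trivial bundle is flat.

\begin{prop}
\label{prop:Unglue}
The map $\Upsilon$ is a homeomorphism between neighborhoods of the base points. Equation \eqref{eq:Thick} is regular there, and $\Upsilon$ is a diffeomorphism on each stratum.
\end{prop}

\begin{proof}
\emph{Step 1: the fibers of $\Upsilon$.} Fix $(\tau,h,I,\by)$ and put $I$ in radial gauge over $Y'$, starting from its frames. Consider the following unknowns: $a\in\sX$, $\nu\in W$, a self-dual form $\zeta\in L^p(Y')$, and a gauge transformation $u$ over $Y'$ with $u=1$ at each point $\infty$. Set
$$
\sF(a,\nu,\zeta,u)=
\begin{pmatrix}
u\big(\Psi_{\hat g_\tau}(I,\zeta)|_{Y'}\big)-\beta(A_0+a)\\
\big(F_{A_0+a}-\sigma(\tau,a,\nu)\big)^{+,g_\tau}\\
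\eta(a)-h
\end{pmatrix}
\in L^p_1(Y')\oplus L^p(Y)\oplus H^1_{A_0}.
$$
At a zero of $\sF$, the connections $\Psi(I,\zeta)|_\Omega$ and $A_0+a$ are glued by $u$ to give a point of $\sN$ with $\hat A\cong\Psi(I,\zeta)$. By \eqref{eq:PsiReverse}, its image under $\Upsilon$ is $(\tau,h,I,\by)$.

Conversely, take a point of $\sN$ with this image. Let $\zeta=F^+(\hat A)$, and let $u$ compare the radial gauge of $I$ with the product structure. Then $\Psi(I,\zeta)=\hat A$ by \eqref{eq:PsiReverse}, so we have a zero of $\sF$. These two constructions are mutually inverse. Both are continuous by Proposition \ref{prop:Continuity}, since convergent anti-self-dual connections also converge in radial gauge.

\emph{Step 2: the derivative at the base point.} By \eqref{eq:PsiReverse}, the map $(\zeta,u)\mapsto u(\Psi(\Theta,\zeta))$, with $\zeta$ and $u$ now defined over all of $\SSS$, is a diffeomorphism onto an open set of connections containing $\beta A_0$. So variations of $(\zeta,u)$ correspond bijectively to one-forms $b\in L^p_1(\SSS)$. The variation of $\zeta$ vanishes on $\Omega$ exactly when $d_{A_0}^+b=0$ there. The variations of $\zeta$ and $u|_{Y'}$ both vanish exactly when $b=d_{A_0}f$ with $f$ supported in $\bar\Omega$. Thus the derivative of $\sF$ is
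$$
(a,\nu,b)\mapsto\big(b|_{Y'}-\beta a,\ d_{A_0}^+a-\sigma'\nu,\ \eta(a)\big),
$$
where $d_{A_0}^+b=0$ on $\Omega$ and $b$ is taken modulo such forms $d_{A_0}f$.

Suppose that $(a,\nu,b)$ is in the kernel. Then $a$ and $b|_\Omega$ fit together to give an $L^p_1$ form $\tilde a$ on $X$ with $d_{A_0}^+\tilde a=\sigma'\nu$. Hence $\nu=0$. Since $\eta(a)=0$, we have $\tilde a=d_{A_0}f$. The slice condition gives $d_{A_0}f=0$ on $Y$, so $a=0$. By \eqref{eq:Restrict} we may subtract a parallel section to make $f$ vanish on $Y$. So the derivative is injective.

Now let $(\alpha,\vartheta,h)$ be given, and extend $\alpha$ over $\SSS$. Choose $\tilde a$ and $\nu$ so that $d_{A_0}^+\tilde a-\sigma'\nu$ equals $\vartheta$ on $Y$ and $-d_{A_0}^+\alpha$ on $\Omega$. By adding a harmonic form and an exact form to $\tilde a$, arrange that $a=\tilde a|_Y$ lies in $\sX$ and $\eta(a)=h$. Then $(a,\nu,\beta\tilde a+\alpha)$ is a preimage. So the derivative is an isomorphism.

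\emph{Step 3: conclusion.} By Proposition \ref{prop:Continuity}(3), $\sF$ and its derivative in the unknowns are jointly continuous in the unknowns and the point of $\Gl$. By the implicit function theorem with a continuous parameter, the zeros near the base point form the graph of a continuous map on a neighborhood in $\Gl$. By Step 1, $\Upsilon$ is a local homeomorphism. On a fixed level, neither $\sF$ nor $\Psi(\hat A,0)$ involves $\by$, and both are smooth in the remaining variables. So $\Upsilon$ and its inverse are smooth on strata.

It remains to show that any self-dual form $\vartheta$ lies in the range of the linearization of \eqref{eq:Thick}. Differentiating $\Psi(\hat A,\cdot)$ solves $d_A^+b=\vartheta$ over $\Omega$. Cut off $b$ and add an infinitesimal gauge transformation to restore the slice condition. The remaining error is supported in $Y$. It lies in the range because the derivative of $\sF$ is surjective near the base point.
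\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Gluing}]
Take $W=H^2_{A_0}$ and $\sigma=\beta_0\nu$. Here $\beta_0\ge0$ vanishes near $\bx$ and is close enough to $1$ in $L^1$ that $(\beta_0\nu,\nu)_{L^2}>0$ for $\nu\ne0$, and $\delta$ is chosen after $\beta_0$. All the constructions are then $\Gamma$-equivariant. Propositions \ref{prop:Unglue} and \ref{prop:Metric} identify a neighborhood in $\sN$ with a neighborhood $\sO$ of $(0,0,o)$. Let $\bchi=\nu$, and let $\bga$ forget $\iota$ and $\nu$.

By the slice theorem, an ideal connection near $([A_0],\bx)$ admits an identification $\iota$ with $a\in\sX$ small. This identification is unique, and varies continuously, up to the action of $\Gamma$. Moreover, $\nu$ is determined by $(\tau,A,\iota)$, and it vanishes exactly when $A$ is $g_\tau$-anti-self-dual. The three assertions follow.
\end{proof}

\section{Characteristic classes of ideal connections}
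\label{sec:Classes}
From now on $G=\SU(2)$ and coefficients are rational. By the ADHM construction \cite{D84}, \cite[\S 3.4]{DK}, $\barM_k$ is homeomorphic to an irreducible complex affine variety of dimension $4k$, with $M_k$ open and dense. Dilations make it a cone with vertex $o$, and $\barM_1=\RR^4\times\CC^2/{\pm1}$.

Let $\TT$ be the diagonal torus of $\SU(2)$ modulo $\pm1$. It fixes $\Sym^k(\RR^4)\subset\barM_k$ and acts freely elsewhere. For a $\TT$-space $Z$ we write $Z_q=(Z\times S^{2q+1})/\TT$, and $t$ denotes the generator of $H^2(\cp^q)$.

\subsection{Germs of ideal connections}
A \emph{family} is a submersion $\sU\to B$ of oriented manifolds with four-dimensional fibers, together with a Hermitian line bundle $L\to\sU$. The fibers need not be compact. Fix $\ell\ge1$, and let $S$ be the fiberwise $\ell$-th symmetric product. It is an oriented rational homology manifold.

For an open set $U\subset\sU$, let $Z(U)$ be the set of isomorphism classes of tuples $(b,g,E,A,\by,\phi)$, where
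\begin{itemize}
\item $b\in B$ and $g$ is a metric on the fiber $U_b$;
\item $E\to U_b$ is a rank-two Hermitian bundle with determinant $L$;
\item $(A,\by)$ is an ideal connection with $|\by|\le\ell$, and $A$ is anti-self-dual near $\by$;
\item $\phi$ is an $L^p_{2,\loc}$ section of $E$, which is nowhere zero if $|\by|=\ell$.
\end{itemize}
Let $Z^0(U)$ be the subset where $|\by|=\ell$. For compact $K\subset S$, let $Z_K\subset Z^0$ be the subset where $\by\in K$. Multiplication of $\phi$ by unit scalars defines an action of $\TT$, because $-1$ is a gauge transformation.

A sequence \emph{converges} if $b$ and $g$ converge, $(A,\by)$ converges tamely, and $\phi$ converges off the limiting cycle. Convergence is on compact sets, in local product structures for $\sU\to B$. If a subsequence and its limit lie in $Z^0$, we also require that $(A,\phi)$ converge across the cycle along that subsequence. Singular chains are formed from sequentially continuous simplices; in $Z_q$ we use those which lift to $Z\times S^{2q+1}$. By tameness, the preimage of $Z_K$ in a simplex is closed.

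Let $\sK$ be the complex of sheaves on $S$ associated to
$$
O\longmapsto\varinjlim_U\,C_*\big(Z(U)_q,\,(Z(U)\less Z_{\bar O})_q\big).
$$
Here $O$ is open and precompact, and $U$ runs over the neighborhoods of the union of the cycles in $\bar O$. Define $\sK^0\subset\sK$ in the same way from $Z^0$. Since simplices are compact, the stalks at $\bx$ are given by the same formula with $\bar O$ replaced by $\{\bx\}$.

Let $\bx=\sum k_ix_i$ lie over $b_0$. Put $M=\prod\barM_{k_i}$ and $M^0=\prod\Sym^{k_i}(\RR^4)$. Fix a bump function $\rho\ge0$ supported near $\infty$. For a framed instanton $I$, let $\phi_I$ solve
$$
(\nabla_I^*\nabla_I+1)\phi_I=\rho e_1,
$$
where $e_1$ is the first frame vector, extended by radial gauge. By Kato's inequality $\phi_I$ is uniformly bounded, so the argument of Proposition \ref{prop:Continuity}(1) shows that it varies continuously off the ideal points. If $I$ is flat, $\phi_I$ is a positive function times a parallel section.

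Choose oriented fiber coordinates centered at the $x_i$ and trivializations of $L$. Restricting $(g_\circ,I,\by,\phi_I)$ to the unit balls defines a continuous equivariant map from a neighborhood of $(b_0,o)$ in $B\times M$ to some $Z(U)$. We call it a \emph{standard map}.

\begin{lem}
\label{lem:Stalk}
Every homology class in the stalk at $\bx$ of $\sK$, $\sK^0$ or $\sK/\sK^0$ is the image, under some standard map, of a class in the corresponding local homology of $B\times M$, $B\times M^0$ or the pair.
\end{lem}

\begin{proof}
Let $T$ be the disjoint union of the simplices of a representing chain, and let $T_0\subset T$ be the compact preimage of $Z_\bx$. By subdivision we may replace $T$ by an arbitrarily small neighborhood of $T_0$, and we may shrink $U$. We give a sequence of deformations. Each is equivariant, depends only on the point of $Z$, and preserves $Z^0$, $Z_\bx$ and their complements.

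Choose coordinates and trivialize $L$. First pull back by the linear maps $g(x_i)^{-s/2}$, $0\le s\le1$, so that the metrics become Euclidean at the centers.

Wherever $\phi\ne0$, the section $\phi/|\phi|$ trivializes $E$. On $T_0$ the resulting connection forms lie in a compact subset of $L^p_1$. So, after rescaling the coordinates by a large factor and shrinking $T$, the following hold.
\begin{itemize}
\item $A$ is anti-self-dual on the union $\Omega$ of the unit balls, and $\by\subset\Omega$.
\item The cut-off metrics $\hat g$ lie in $\sG_\ell$.
\item On the annuli $\frac12\le|x|\le3$, $\phi$ is nowhere zero and the connection form is as small as we wish in $L^p_1$. For points of $Z^0$ the same is true on the balls $|x|\le3$.
\end{itemize}
Cutting off in this gauge gives a framed connection $\hat A$ over $\SSS$, as in \S\ref{sec:Gluing}.

Deform $g$ conformally to $\hat g$ over $\Omega$. Next follow $\Psi_{\hat g}(\hat A,(1-s)F^+_{\hat A})$ to a $\hat g$-anti-self-dual connection $A'$. Then follow $(g_s,\Psi_{g_s}(A',0))$, where $g_s$ is the segment from $\hat g$ to $g_\circ$, to reach an instanton $I$; this is allowed by \eqref{eq:MetricSmall}. All these connections are anti-self-dual on $\Omega$. They lie on the same bundle, so we can keep $\phi$ and $\by$ fixed. The deformations are continuous by Proposition \ref{prop:Continuity}, applied with empty exceptional set along $Z^0$. At the end, $T_0$ is mapped to $o$.

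Finally, move $\phi$ linearly to $\phi_I$. For points of $Z^0$, the flat connection $I$ has a small connection form in the gauge defined by $\phi$. Hence $\phi_I/|\phi_I|$ is close to $\phi/|\phi|$ on $\Omega$, and no zeros appear. The chain now factors through a standard map.
\end{proof}

\subsection{The localized fundamental class}
Put $d=\dim B+8\ell$. Since $M$ and $M^0$ are cones, the three groups in Lemma \ref{lem:Stalk} are the Borel--Moore homology groups of the products of $\RR^{\dim B}$ with $M_q$, $M^0_q$ and $(M\less M^0)_q$. The last product is an $S^{2q+1}$ bundle over a space of dimension $d-1$. We conclude:
\begin{enumerate}
\item[(a)] The homology sheaves of $\sK$ vanish above degree $d+2q$. In the sheaf $\sH$ of that degree, each germ is a multiple of the image of the fundamental class under a standard map.
\item[(b)] The map $\by:Z^0\to S$ induces a quasi-isomorphism from $\sK^0$ to the sheaf of chains of $S\times\cp^q$. Indeed, its composition with a standard map is a chart of $S$.
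\item[(c)] The homology sheaves of $\sK/\sK^0$ vanish in degrees $d\le j\le2q$.
\end{enumerate}

Write $\HH_j$ for hypercohomology in degree $-j$, and let $O\subset S$ be open. By (a), $\HH_{d+2q}(O;\sK)=\Gamma(O;\sH)$. By (b), $\HH_j(O;\sK^0)$ is the Borel--Moore homology of $O\times\cp^q$; see \cite{Br}. By (c), $\HH_j(O;\sK^0)\to\HH_j(O;\sK)$ is an isomorphism for $d\le j<2q-\dim S$.

Hence, for $\alpha\in\Gamma(O;\sH)$ and $q\gg r\gg0$, there is a unique series
$$
\loc(\alpha)=\sum_jc_j(\alpha)\,t^{-2\ell-j},\qquad c_j(\alpha)\in H^{2j}(O),
$$
such that $t^r\cap\alpha$ is the image of $t^r\loc(\alpha)\cap[O\times\cp^q]$. It does not depend on $r$. The Gysin maps for $\cp^q\subset\cp^{q+1}$ commute with the construction, so the choice of $q$ is immaterial.

\begin{lem}
\label{lem:Constant}
The map $c_0$ is an isomorphism from $\sH$ to the constant sheaf $\QQ$.
\end{lem}

\begin{proof}
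By (a), it suffices to show that $c_0\ne0$ on the image of the fundamental class of $B\times M$. By naturality, $\loc$ of that image is the usual localization of the equivariant fundamental class of $B\times M$ to its fixed set. Its leading coefficient is locally constant, so we may compute it at a cycle of distinct points. There $M$ is locally $\barM_1^\ell$, by Theorem \ref{thm:Gluing} for $S^4$. The weights on $\CC^2$ are $\pm t/2$, so each factor $\CC^2/{\pm1}$ contributes $\pm2t^{-2}$. Thus $c_0=\pm2^\ell$.
\end{proof}

We define $\sC_\ell(\sU)=\loc(\alpha)$, where $\alpha$ is the global section of $\sH$ with $c_0(\alpha)=2^\ell$. We also set $\sC_0=1$.

The class $\sC_\ell$ is compatible with restriction to open subsets of $\sU$, by construction. It is compatible with replacing $\sU$ by $B'\times\sU$, because the cross product $[B']\times\alpha$ has the same leading coefficient as $\alpha$. Finally, it is compatible with restriction from a base $B'\times\RR^a$ to $B'\times\{\mathrm{pt}\}$. Indeed, by lifting the coordinate vector fields we identify a neighborhood of the restricted family $\sU'$ with an open subset of $\sU'\times\RR^a$.

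\subsection{Universality}
Tautological polynomials define classes on the $\ell$-fold fiber product $\sU^\ell$ of any family, using $L$ and the vertical tangent bundle.

\begin{prop}
\label{prop:Universal}
There are tautological polynomials $C_{\ell,j}$ such that, for every family, the pullback of $\sC_\ell(\sU)$ to $\sU^\ell$ is $\sum_jC_{\ell,j}\,t^{-2\ell-j}$.
\end{prop}

\begin{proof}
Fix $j$ and take $N$ large. Let $\mathsf M=\mathrm{Gr}\times\cp^N\times\RR^N$, where $\mathrm{Gr}$ is the Grassmannian of oriented four-planes in $\RR^N$. Let $L$ be the hyperplane bundle. The tautological four-plane bundle is a subbundle of $T\RR^N\subset T\mathsf M$; let $\mathsf W$ be its orthogonal complement in $T\mathsf M$.

A section $f$ of $\mathsf W$ over $B'\times\mathsf M$ defines a family over $B'$, namely the set of zeros of $f$ at which $df|_{\mathsf W}$ has positive definite symmetric part. Its vertical tangent bundle is isomorphic to the tautological bundle.

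Choose a finite-dimensional space $\mathsf P$ of sections of $\mathsf W$ over $\mathsf M$ in which the one-jets at any $\ell$ distinct points can be prescribed. For example, embed $\mathsf M$ in a Euclidean space and multiply generating sections by polynomials of degree at most $2\ell$. Let $\sU_0\to\mathsf P$ be the family defined by the universal section.

Stratify $\sU_0^\ell$ by coincidences among the points. A stratum with $m$ distinct points is an open subset, with non-empty convex fibers, of a vector bundle over the configuration space of $m$ points in $\mathsf M$. So in degrees at most $2j+1$ its cohomology is $\QQ[e,p_1,c_1]^{\otimes m}$. This vanishes in odd degrees, so the Gysin sequences of the stratification split. Therefore $H^{2j}(\sU_0^\ell)$ has a basis consisting of the classes of the diagonals multiplied by monomials in $e$, $p_1$ and $c_1$. Define $C_{\ell,j}$ by expressing the $j$-th coefficient of $\sC_\ell(\sU_0)$ in this basis.

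Now let $\sU\to B$ be a family with $\dim\sU\ll N$. Embed $\sU$ properly in $\RR^N$. Together with the vertical Gauss map and a classifying map for its line bundle, this embeds $\sU$ in $B\times\mathsf M$ with normal bundle $\mathsf W$. Choose a section $f$ which vanishes on $\sU$ and has $df|_{\mathsf W}=1$ there. Let $\sU_1$ be the family over $B\times\mathsf P\times\RR$ defined by $\mathsf p+sf$.

The restriction of $\sU_1$ to $s=0$ is $B\times\sU_0$, where the desired identity holds. The inclusion $B\times\sU_0^\ell\subset\sU_1^\ell$ is transverse to the strata and is a homotopy equivalence on each, by the same convexity. So it induces an isomorphism on cohomology, and the identity holds for $\sU_1$. The restriction of $\sU_1$ to $(\mathsf p,s)=(0,1)$ contains $\sU$ as an open subset, so the identity holds for $\sU$.

Applying this to $\sU=\sU_0$, with a much larger value of $N$, shows that $C_{\ell,j}$ does not depend on $N$.
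\end{proof}

\section{The wall-crossing formula for Donaldson invariants}
\label{sec:Wall}

\subsection{Links of reducibles}
We recall the standard reduction to links; see \cite[\S\S 4.3, 9.2]{DK}, \cite[\S 2]{KrM} and \cite[\S 2]{FL}. Join $g_-$ to $g_+$ by a generic path $g_\tau$. The irreducible parameterized moduli spaces of all levels are then regular, and the period point crosses the walls transversely. Generic geometric representatives for $z$ cut out an oriented one-manifold in the top level. By dimension counting, its closure meets no irreducible point of a lower level. So $D^w_{X,g_+}(z)-D^w_{X,g_-}(z)$ is the sum of its intersection numbers with the links of the families of ideal reducibles.

Fix one such family, occurring at $\tau=0$, say. It is given by a class $\lambda$, with $\xi=w-2\lambda$ and $\ell=\kappa+\xi^2/4$, and it equals
$$
F=J\times\Sym^\ell(X).
$$
The reducible connection $A_\theta$, $\theta\in J$, preserves a line subbundle $L_\theta$ with $c_1(L_\theta)=\lambda$. These form a line bundle over $J\times X$ with first Chern class $\lambda+c_1(\sP)$, and the adjoint bundle of $A_\theta$ is $\RR\oplus\sL_\xi|_\theta$. The curvature of $A_\theta$ is a non-zero harmonic form which does not depend on $\theta$.

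\subsection{A thickened neighborhood}
\label{subsec:Thick}
We first construct a circle bundle near $F$. For a connection $A$ on a bundle $E$, let $\Lambda(A,\theta)$ be the lowest eigenvalue of $\nabla^*\nabla$ on $E\otimes L_\theta^{-1}$, using the metric $g_0$.

The eigenvalues of this operator are continuous in the Uhlenbeck topology. Indeed, cutting off the eigensections of the limit gives upper bounds. Conversely, by Kato's inequality, unit eigensections with bounded eigenvalues are uniformly bounded. So a subsequence converges, off the ideal points and in $L^2$, to a finite-energy eigensection of the limit. This also shows that eigensections of simple eigenvalues converge, up to phase.

The number $\Lambda(A_{\theta_0},\theta)$ is small only when $\theta$ is near $\theta_0$. There it is a simple eigenvalue and an even function of $\theta-\theta_0$. For $A$ near $F$, let $\theta(A)$ be the center of mass of $\rho_0(\Lambda(A,\theta))\,d\theta$, where $\rho_0$ is a bump function at $0$ with small support. Then $\theta(A_{\theta_0})=\theta_0$. A \emph{framing} of $A$ is a unit lowest eigensection $\phi$ of $E\otimes L_{\theta(A)}^{-1}$. The group $\TT$ acts on framings. We identify $\TT$ with $\mathrm U(1)$, here and in \S\ref{sec:Classes}, so that it acts on $\sL_\xi$ with weight one.

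Next we thicken the equation. Choose disjoint closed balls $O_0,\dots,O_\ell$ in $X$. Choose functions $0\le f_j\le1$ with disjoint supports, such that $f_j=1$ near $O_j$. Let $m_j(A,\by)$ be the integral of $f_j$ against the charge measure of $(A,\by)$ minus that of $A_\theta$. At each point of $F$, some $m_j$ vanishes, and the cycle avoids $O_j$ whenever $m_j<1$.

Over $O_j$ we may identify all the $A_\theta$ with one connection. By unique continuation, its stabilizer is a circle. If $A|_{O_j}$ is close to it, let $\iota_j$ be the Coulomb gauge given by the slice theorem on $O_j$. We fix its phase by requiring that $\phi$ have positive inner product over $O_j$ with the framing of $A_\theta$. By unique continuation and compactness of $J$, there is a finite-dimensional invariant space $W_j$ of smooth self-dual forms, supported in $O_j$, which maps onto $H^2_{A_\theta}$ for every $\theta$.

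Let $\rho$ be a smooth function equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Consider framed tuples $(\tau,u,\nu,A,\by,\phi)$, with $u\in\RR^{\ell+1}$ and $\nu\in\bigoplus W_j$, such that
\begin{equation}
\label{eq:GlobalThick}
\Big(F_A-\sum_j\rho(u_j)\,\iota_j^{-1}\nu_j\Big)^{+,g_\tau}=0 .
\end{equation}
They include $F$, with $u=m$ and $\nu=0$. Let $N$ be a small invariant neighborhood of $F$ among them, and let $N^0\subset N$ be the subset where $|\by|=\ell$. Define
$$
\bchi=(u-m,\nu):N\to V'=\RR^{\ell+1}\oplus\bigoplus W_j,\qquad\sM=\bchi^{-1}(0).
$$
Then $\sM/\TT$ is a neighborhood of $F$ in the parameterized ideal moduli space.

\begin{lem}
\label{lem:N}
\begin{enumerate}
\item Near $(\theta,\sum k_ix_i)\in F$, the space $N$ is homeomorphic to an open subset of $\RR^a\times\prod\barM_{k_i}$, for some $a$, by a map preserving cycles. The top level of $N$ is an oriented manifold, and $\TT$ acts freely on $N\less N^0$.
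\item The space $N^0$ is a neighborhood of the zero section in an equivariant vector bundle $V\to F$. The derivative of $\bchi$ is an isomorphism $V_\RR\to V'_\RR$ between the fixed parts. The parts of weight one satisfy $V_\CC-V'_\CC=\Ind_\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
Near the given point, the only balls $O_j$ which contribute to \eqref{eq:GlobalThick} avoid the cycle. So we may assume that they lie in the domain $Y$ of \S\ref{sec:Gluing}. Framings $\phi$ correspond homeomorphically to slice gauges $\iota$ over $Y$, by the same normalization of the phase. The gauge $\iota_j$ differs by a continuous phase from one which is a smooth function of $a\in\sX$, and we absorb this phase into $\nu_j$.

Choose $j$ with $m_j=0$ at the given point, and a subspace $W\subset W_j$ mapping isomorphically onto $H^2_{A_\theta}$. Treat $\tau$, $u$ and the remaining components of $\nu$ as parameters. Propositions \ref{prop:Unglue} and \ref{prop:Metric} give the local model and the regularity of the equation. The determinant line of the deformation complex therefore orients the top level \cite{D87}. A point with non-trivial stabilizer has a reducible connection. Its curvature is harmonic near the cycle and cannot concentrate, so the point lies in $N^0$. This proves (1).

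On $N^0$ the equation does not involve $\by$. So $N^0$ is open in the product of a smooth $\TT$-manifold with $\Sym^\ell(X)$, and we take a tubular neighborhood of $F$ fiberwise over $\Sym^\ell(X)$. The complex $V\to V'$ is a finite-dimensional reduction of the linearized parameterized equation, modulo $TJ$. Its part of weight one represents $\Ind_\xi$. Its fixed part is acyclic because the wall is crossed transversely.
\end{proof}

By (1), $N$ has an equivariant fundamental class in Borel--Moore homology. Let $[\sM]$ be its cap product with the pullback of the Thom class of $V'$. On the irreducible top level $\bchi$ vanishes transversely, so $[\sM]$ restricts to the fundamental class there. Since $F$ is a polyhedron, we may shrink $N$ and choose an invariant retraction $\pi:N\to F$ which extends the projection of $V$.

\subsection{Localization}
The action on $\sM\less F$ is free. So, for large $r$, the class $t^r\cap[\sM]$ is the image of $t^r\loc[\sM]\cap[F]$ for some $\loc[\sM]\in H^*(F)[t,t^{-1}]$. If $\mathbf L\subset\sM/\TT$ is the link of $F$ and $\alpha$ is an equivariant cohomology class on $\sM$, then
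\begin{equation}
\label{eq:Residue}
\langle\alpha,[\mathbf L]\rangle=\Res_{t=0}\int_F\alpha\,\loc[\sM].
\end{equation}

We recall the proof of this familiar formula. By freeness there is an equivariant map $\psi:\sM\to\CC^s$, for some $s$, with zero set $F$. Near $F\times0$, the pushforward of $[\sM]$ by $(\pi,\psi)$ is $\gamma\cap[F\times\CC^s]$ for some $\gamma\in H^*(F)[t]$. Then $\loc[\sM]=t^{-s}\gamma$, and $[\mathbf L]$ maps to $\gamma\cap[F\times\cp^{s-1}]$. Since $\alpha=\pi^*(\alpha|_F)$ near $F$, formula \eqref{eq:Residue} follows.

\begin{prop}
\label{prop:Loc}
We have $\loc[\sM]=\pm\epsilon\,(-1)^{\lambda^2}\sC_\ell/e(\Ind_\xi)$. The first sign is that of $\frac{d}{d\tau}\,\xi\cdot\omega(g_\tau)$, and $\epsilon$ is a sign depending only on $\ell$, $\kappa$ and $b_1(X)$.
\end{prop}

\begin{proof}
Suppose $\ell\ge1$. Apply \S\ref{sec:Classes} to the family $J\times X\to J$ with line bundle $\sL_\xi$, for which $S=F$. The assignment
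$$
(\tau,u,\nu,A,\by,\phi)\mapsto\big(\theta(A),g_\tau,E\otimes L_{\theta(A)}^{-1},A,\by,\phi\big)
$$
is a continuous equivariant map $N\to Z(J\times X)$, and the preimage of $Z^0$ is $N^0$.

Extend the tautological section of $\pi^*V$ from $N^0$ to a continuous equivariant section over $N$, and let $\Phi$ be the pullback of the Thom class of $V$. The zero set of the section meets $N^0$ in $F$. So cap product with $\Phi$ gives maps
$$
H_j(N_q,N_q\less F_q)\to H_{j-\dim V}(N_q,N_q\less N^0_q)\to\HH_{j-\dim V}(F;\sK),
$$
where $\dim V$ denotes the rank. Since $\dim N=\dim V+\dim J+8\ell$, the image of $[N]$ has top degree. By Lemma \ref{lem:Constant} and connectedness of $F$, it is a rational multiple $A_F$ of the section which defines $\sC_\ell$.

For large $r$, the class $t^r\cap[N]$ comes from a class $\gamma\cap[V]$ on $N^0$, with $\gamma\in H^*(F)[t]$. The maps above take it to the image of $\gamma\cap[F\times\cp^q]$. By the definition of $\sC_\ell$, we have $\gamma=A_Ft^r\sC_\ell$. Now localize further from $V$ to $V_\RR$, and cap with the Thom class of $V'$. By Lemma \ref{lem:N}(2),
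\begin{equation}
\label{eq:UpToConstant}
\loc[\sM]=A'_F\,\sC_\ell\,\frac{e(V'_\CC)}{e(V_\CC)}=A'_F\,\frac{\sC_\ell}{e(\Ind_\xi)},
\end{equation}
where $A'_F=\pm A_F$. For $\ell=0$ we have $N=N^0$, and \eqref{eq:UpToConstant} is immediate.

It remains to determine the constant. We use the following properties of Donaldson's orientations $o(w)$; see \cite[\S 3]{D87} and \cite[\S 7.1.6]{DK}.
\begin{enumerate}
\item[(i)] The orientations $o(w)$ and $o(w-2\lambda)$ differ by $(-1)^{\lambda^2}$.
\item[(ii)] At a reducible connection on $\CC\oplus L$, the orientation $o(c_1(L))$ is the product of the homology orientation and the complex orientation.
\item[(iii)] Near a cycle of $\ell$ distinct points, the moduli space is described by the equivariant Kuranishi model of \cite{D86} and \cite[\S 8.2]{DK}. Its orientation there is the product of the orientation of the background with a fixed orientation on each of the $\ell$ copies of $M_1$.
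\end{enumerate}
For $\ell=0$, properties (i) and (ii) give $A'_F=\pm\epsilon(-1)^{\lambda^2}$. The first sign is the degree of the map from the parameter $\tau$ to the obstruction space $H^+(X;\RR)$.

For $\ell\ge1$ we have $n+2\ell\ge1$, since $\xi^2\le-1$. By \eqref{eq:Residue} and \eqref{eq:UpToConstant}, $2^\ell A'_F$ is the pairing of $[\mathbf L]$ with the product of $t^{n+2\ell-1}$ and the class dual to a point of $F$. We may take that point to be a cycle of distinct points and compute in the model of (iii). Each copy of $\barM_1$ multiplies the answer for $\ell=0$ by $2$, up to a fixed sign. This gives the stated constant.
\end{proof}

\subsection{The cohomology classes}
Let $\sI\subset N\times X$ be the set of pairs in which the point of $X$ belongs to $\by$. The adjoint bundles form an equivariant $\SO(3)$ bundle over the complement of $\sI$.

\begin{lem}
\label{lem:Mu}
The class $-\frac14p_1$ of this bundle extends uniquely to an equivariant class $\bar c$ on $N\times X$. For $\alpha\in H_*(X)$, the pullback of $\bar c/\alpha$ to $J\times X^\ell$ is $\mu_\xi(\alpha)$.
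\end{lem}

\begin{proof}
Stratify $N$ by level and multiplicities. Apply Lemma \ref{lem:N}, and Theorem \ref{thm:Gluing} for $S^4$. They show that the normal slice to a stratum with $\by\ne\emptyset$ is a product of cones $\barM_k/\RR^4$. Its link is non-empty and connected. Over that stratum, $\sI$ is a covering space, and its normal slice has an additional factor $\RR^4$. So the local cohomology along each such piece of $\sI$ vanishes in degrees at most $5$. The same then holds for $\sI$, and removing $\sI$ does not change $H^4$.

Over $F$, the bundle is $\RR\oplus\sL_\xi$. So $\bar c+\frac14(c_1(\sL_\xi)+t)^2$ is supported on $\sI|_F\cong J\times\Sym^{\ell-1}(X)\times X$. This is a connected rational homology manifold of codimension four, so the class is a multiple of its dual. The integral of $\bar c$ over $X$ is locally constant on $N$ and equals $\kappa$ on the top level. Since $\kappa=\ell-\xi^2/4$, the multiple is $1$. This is \eqref{eq:Mu}.
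\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem \ref{thm:Wall}]
The geometric representative for $\alpha$ is defined by restricting connections to a neighborhood of a cycle in $X$. On the open subset of $\mathbf L$ where $\by$ avoids the closure of that neighborhood, $\bar c/\alpha$ is the usual $\mu$-class. So it lifts to a class supported on the union of the representative and the complement of that open set. By the usual dimension count, the supports belonging to the factors of a monomial $z$ meet $\mathbf L$ only in the transverse intersection points of the top level.

Hence the intersection number with $\mathbf L$ is the pairing of $[\mathbf L]$ with the product of the classes $\bar c/\alpha$. By \eqref{eq:Residue}, Propositions \ref{prop:Universal} and \ref{prop:Loc}, and Lemma \ref{lem:Mu}, it equals the term of the theorem belonging to $\lambda$, multiplied by the sign of the crossing.

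The classes $\lambda$ and $w-\lambda$ describe the same reducibles. For each such pair, the signed number of crossings is zero if $\xi\cdot\omega_-$ and $\xi\cdot\omega_+$ have the same sign. Otherwise it is $1$ for the member of the pair with $\xi\cdot\omega_-<0<\xi\cdot\omega_+$. Summing gives the formula.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KM}]
The diagonal classes, $c_1(\sP)$, and the rational classes $e(TX)$ and $p_1(TX)$ are determined by the oriented cohomology ring of $X$. By the index theorem for families, the Chern character of $\Ind_\xi$ is determined by these and by $\xi$. This proves the first assertion.

If $b_1(X)=0$, then $J$ is a point and $e(\Ind_\xi)=t^n$. The integral over $X^\ell$ is a universal sum of products of integrals over $X$ of degree-four monomials in $\xi$, $e(TX)$, $p_1(TX)$ and the duals of $h$ and $x$. These integrals are $\xi^2$, $\langle\xi,h\rangle$, $Q_X(h)$, $1$, the Euler characteristic, and three times the signature.
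\end{proof}

\end{document}
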